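\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\init}{in}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ex}{\mathrm{ex}}

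\begin{document}

\title{Squares of Nef Classes of Codimension Two Are Nef}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck asked whether a product of nef cycle classes is nef, and Debarre, Ein, Lazarsfeld and Voisin found two nef classes of codimension two with negative product. We settle the question for squares. On smooth complex projective varieties, the square of a nef class of codimension $k$ is always nef if and only if $k \le 2$. It follows that on a fourfold, a nef class of codimension two with self-intersection zero is pseudoeffective.

The proof bounds the self-intersection from below in terms of polarizations on birational models. For a smooth connected surface $S$ with nef normal bundle in a fourfold, we also prove a bound from above, the sharp Hodge index inequality $(S^2)(h^4) \le 2(S \cdot h^2)^2$ for nef $h$. The two bounds imply that a fourfold contains at most two pairwise disjoint such surfaces of positive self-intersection. The quadric contains two.
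\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a smooth complex projective variety. A numerical class of codimension $k$ on $V$ is \emph{nef} if it has nonnegative degree on every $k$-dimensional subvariety. This paper determines the codimensions in which the square of a nef class must be nef. The answer is recorded in the last column of the following table.

\begin{table}[htpb]
\centering
\begin{tabular}{ccc}
\toprule
\textbf{Codimension} & \textbf{Product of Two Nef Classes} & \textbf{Square of a Nef Class} \\
\midrule
$1$ & nef & nef \\
$2$ & not always nef & nef \\
$\ge 3$ & not always nef & not always nef \\
\bottomrule
\end{tabular}
\end{table}

The first row is Kleiman's theorem \cite{Kleiman}. In 1964, Grothendieck asked whether nef classes of higher codimension are pseudoeffective and whether their products are nef; see the introduction of \cite{DELV}. Debarre, Ein, Lazarsfeld and Voisin \cite{DELV} answered both questions in the negative, using classes of codimension two on abelian fourfolds. Ottem \cite{Ottem} later found examples on hyperk\"ahler fourfolds. A negative product in codimension two readily gives a negative square in every higher codimension, which accounts for the last row. What remains is the square of a class of codimension two.

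\begin{theorem}[see Theorem~\ref{thm:square}]\label{thm:intro_square}
Let $\alpha$ be a nef class of codimension two on a smooth complex projective variety. Then $\alpha^2$ is nef. The corresponding statement is false in every codimension $k \ge 3$.
\end{theorem}

The closest earlier result that we know is its counterpart in linear algebra. B\l ocki and Pli\'s \cite{BP} proved that the square of a weakly positive $(2,2)$-form is weakly positive, and that this fails in higher degree. Their theorem covers the classes that contain a closed weakly positive form. Nefness is only a numerical condition, and our proof does not pass through such a representative.

Theorem~\ref{thm:intro_square} limits how negative a product can be. By duality, it also produces effective cycles.

\begin{corollary}[see Corollary~\ref{cor:psef}]
Let $\alpha$ and $\beta$ be nef classes of codimension two on a smooth projective fourfold. Then $\alpha \cdot \beta \ge -\sqrt{(\alpha^2)(\beta^2)}$. If $\alpha^2 = 0$, then $\alpha$ is pseudoeffective.
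\end{corollary}

We deduce Theorem~\ref{thm:intro_square} from a quantitative statement in dimension four. For a nef class $\alpha$ of codimension two on a smooth projective fourfold $X$, set
\[ \fm(\alpha) \coloneqq \inf_{\pi, h} \frac{\pi^*\alpha \cdot h^2}{\sqrt{h^4}}, \]
where $\pi \colon Y \to X$ runs over the birational morphisms from smooth projective varieties and $h$ over the nef and big divisor classes on $Y$. This is a version for surface classes of the polar transform of the volume, studied for curve classes by Lehmann and Xiao \cite{LX}.

\begin{theorem}[see Theorem~\ref{thm:lower}]\label{thm:intro_lower}
Every nef class $\alpha$ of codimension two on a smooth projective fourfold satisfies
\[ \alpha^2 \ge \fm(\alpha)^2. \]
\end{theorem}

Equality holds when $\alpha$ is the square of an ample class. For the class of a surface with nef normal bundle, the inequality can be reversed at the cost of a factor of two.

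\begin{theorem}[see Theorem~\ref{thm:upper}]\label{thm:intro_upper}
Let $S$ be a smooth connected surface with nef normal bundle in a smooth projective fourfold $X$. Then $S^2 \le 2\,\fm(S)^2$. In particular, every nef divisor class $h$ on $X$ satisfies
\[ (S^2)(h^4) \le 2\,(S \cdot h^2)^2. \]
The constant $2$ is optimal.
\end{theorem}

On a surface, the Hodge index theorem forces two curves of positive self-intersection to meet. In higher codimension, Hartshorne \cite[Ch.~III, 4.5]{Hartshorne} conjectured the analogous statement for subvarieties with ample normal bundles; see \cite{Peternell} for a discussion. For nef normal bundles the analogue is false, as two disjoint planes in a four-dimensional quadric show. Theorems~\ref{thm:intro_lower} and~\ref{thm:intro_upper} together show that there are no larger disjoint families.

\begin{theorem}[see Theorem~\ref{thm:three}]\label{thm:intro_three}
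In a smooth projective fourfold, among any three smooth connected surfaces with nef normal bundles and positive self-intersections, some two meet.
\end{theorem}

Here is the idea behind Theorem~\ref{thm:intro_lower}. Suppose that the infimum defining $\fm(\alpha)$ is attained at an ample class $H$. Then $\alpha H = \mu H^3$ for a constant $\mu$, so $\alpha - \mu H^2$ is primitive. The Hodge--Riemann relations give $(\alpha - \mu H^2)^2 \ge 0$, which is the desired inequality. In general, we have only a minimizing sequence, and it may run through infinitely many models. The Hodge--Riemann relations still apply if the error $\alpha H - \mu H^3$ is small in the norm defined by $H$ itself. However, these norms degenerate along the sequence.

Our main step is to correct a minimizing sequence so that the error is small in this sense. We write the error in terms of cubes of auxiliary nef classes of bounded degree, and then add small multiples of these classes to $H$. The new norm controls the old error, and the new error is small because the multiples are small. The norms are modeled on those introduced by Dang and Favre \cite{DF1} for $b$-divisors. The auxiliary classes come from the theorem of Lehmann and Xiao \cite{LX} on roots of movable curve classes, which rests on the differentiability of the volume \cite{BFJ}; see also \cite{DF2}.

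Section~\ref{sec:notation} sets up the language of classes on all models of a fourfold. Section~\ref{sec:linear} introduces the norms and proves estimates that are uniform over these models. Section~\ref{sec:roots} approximates nef curve classes from above by cubes of nef divisor classes. Section~\ref{sec:global} constructs almost critical polarizations and proves Theorems~\ref{thm:intro_square} and~\ref{thm:intro_lower}. Section~\ref{sec:local} proves Theorems~\ref{thm:intro_upper} and~\ref{thm:intro_three} by deformation to the normal cone. Section~\ref{sec:questions} lists some open problems, and Appendix~\ref{sec:appendix} states the results that we quote.

\section{Notation}\label{sec:notation}

All varieties are irreducible and defined over $\CC$. For a smooth projective variety $Y$, we denote by $N^k(Y)$ the space of real cycles of codimension $k$ modulo numerical equivalence. A class is \emph{pseudoeffective} if it is a limit of classes of effective real cycles. We write
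\[ x \ge y \quad\text{if } x - y \text{ is nef}. \]
Nef classes remain nef under pullback and under multiplication by nef divisor classes. We often omit the dot in an intersection product, and we use the same letter for a subvariety and its class.

Let $X$ be a smooth projective fourfold. A \emph{model} of $X$ is a birational morphism $\pi \colon Y \to X$ with $Y$ smooth and projective. We set
\[ \bN^k(X) \coloneqq \varinjlim_Y N^k(Y), \]
where the transition maps are pullbacks, and we suppress these pullbacks from the notation. Any finite set of classes is defined on a common model. Intersection numbers and nefness do not depend on the model, and neither do the volume and the pseudoeffectivity of a divisor class. A curve class $\gamma \in \bN^3(X)$ is nef precisely when $\gamma \cdot D \ge 0$ for all pseudoeffective $D \in \bN^1(X)$.

Every $a \in \bN^1(X)$ decomposes as
\[ a = a_X + a_\ex, \]
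where $a_X \in N^1(X)$ is the pushforward of $a$ and $a_\ex$ is the class of a real combination of exceptional divisors. By the projection formula, $a_\ex \cdot \gamma = 0$ for all $\gamma \in N^3(X)$.

We fix an ample class $\omega \in N^1(X)$ with $\omega^4 = 1$, and we write $\deg a \coloneqq a\,\omega^3$. If $h \in \bN^1(X)$ is nef, then $4(\deg h)\,\omega - h$ is pseudoeffective by Theorem~\ref{thm:volume}(\ref{item:siu}). Hence, for nef classes $h, h_1, \ldots, h_4 \in \bN^1(X)$ and $\gamma \in \bN^3(X)$,
\begin{equation}\label{eq:degree}
0 \le \gamma \cdot h \le 4 (\deg h)(\gamma \cdot \omega) \quad\text{and}\quad 0 \le h_1h_2h_3h_4 \le 4^4 \prod_{i=1}^4 \deg h_i.
\end{equation}
For every $\alpha \in N^2(X)$, we have $C\omega^2 \ge \alpha$ for large $C$. This is seen by representing $\alpha$ by a smooth $(2,2)$-form and $\omega$ by a K\"ahler form.

\section{Linear Theory}\label{sec:linear}

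In this section, $X$ is a smooth projective fourfold. We attach a seminorm on $\bN^1(X)$ to every nef and big class and compare these seminorms. The point of each estimate is that its constant does not depend on the model.

\subsection{Hodge Norms}

\begin{definition}
Let $A, B, H \in \bN^1(X)$ be nef classes with $H^2AB > 0$. For $a \in \bN^1(X)$, set
\[ |a|_{AB;H}^2 \coloneqq \frac{2\,(aHAB)^2}{H^2AB} - a^2AB. \]
If $H$ is nef and big, the \emph{Hodge norm} associated with $H$ is $\|a\|_H \coloneqq |a|_{HH;H}$.
\end{definition}

Write $a = xH + a'$ with $x \in \RR$ and $a'HAB = 0$. Then $a'^2AB \le 0$ by Theorem~\ref{thm:index}, and
\[ a^2AB = x^2H^2AB + a'^2AB, \qquad |a|_{AB;H}^2 = x^2H^2AB - a'^2AB. \]
Thus, $|\cdot|_{AB;H}$ is a seminorm, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
|abAB| \le |a|_{AB;H}\,|b|_{AB;H}.
\end{equation}
If $b$ is nef, then $b^2AB \ge 0$, so
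\begin{equation}\label{eq:nefnorm}
|b|_{AB;H}^2 \le \frac{2\,(bHAB)^2}{H^2AB}.
\end{equation}
If $H$ is ample on a model $Y$, then $\|\cdot\|_H$ is a norm on $N^1(Y)$.

\begin{lemma}\label{lem:mixed}
Let $H$ be nef and big, and let $A$ and $B$ be nef classes with $H \ge A$ and $H \ge B$. Then for all $a, b \in \bN^1(X)$,
\[ |abAB| \le 25\,\|a\|_H\,\|b\|_H. \]
\end{lemma}
\begin{proof}
By continuity, we may assume that $A$, $B$, $H - A$ and $H - B$ are ample on a common model. For $A' \in \{A, H - A\}$, set
\[ t(A') \coloneqq \frac{(aHA'B)^2}{H^2A'B}. \]
Applying \eqref{eq:cs} and \eqref{eq:nefnorm} to the product $a \cdot A' \cdot HB$, we obtain
\[ t(A') \le 2\,|a|_{HB;H}^2\,\frac{H^2A'B}{H^3B}. \]
Hence, $t(A) + t(H - A) \le 2\,|a|_{HB;H}^2$. Moreover, $a^2(H - A)B \le t(H - A)$ by Theorem~\ref{thm:index}. Therefore,
\[ |a|_{AB;H}^2 = 2\,t(A) + a^2(H - A)B - a^2HB \le 5\,|a|_{HB;H}^2. \]
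The same inequality for the pair $(B, H)$ in place of $(A, B)$ gives $|a|_{HB;H}^2 \le 5\,\|a\|_H^2$. Thus, $|a|_{AB;H} \le 5\,\|a\|_H$, and the result follows from \eqref{eq:cs}.
\end{proof}

\begin{corollary}\label{cor:compare}
Let $H$ and $M$ be nef and big classes with $H \ge \theta M$ for some $\theta > 0$. Then
\[ \|a\|_M \le C\,\|a\|_H \]
for all $a \in \bN^1(X)$, where $C$ depends only on $\theta$ and on an upper bound for $H^4/M^4$.
\end{corollary}
\begin{proof}
Lemma~\ref{lem:mixed} with $A = B = \theta M$ gives
\[ |a^2M^2| \le 25\,\theta^{-2}\|a\|_H^2 \quad\text{and}\quad |aM^3| \le 25\,\theta^{-2}\|a\|_H\|M\|_H. \]
By \eqref{eq:nefnorm}, we have $\|M\|_H^2 \le 2\,\theta^{-2}H^4$. Substituting these bounds in the definition of $\|a\|_M$ proves the claim.
\end{proof}

\subsection{Exceptional Classes}

The space $N^1(X)$ is finite-dimensional, so uniform estimates concern the exceptional parts. We need two such estimates.

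\begin{lemma}\label{lem:alpha}
Let $\alpha \in N^2(X)$ be nef. There is a constant $C$ such that for all $a, b \in \bN^1(X)$,
\[ |\alpha\,ab| \le C\,\|a\|_\omega\,\|b\|_\omega. \]
\end{lemma}
\begin{proof}
We first show that $\beta \cdot a_\ex^2 \le 0$ for every nef $\beta \in N^2(X)$. Represent $a_\ex$ by an exceptional real divisor on a model $\pi \colon Y \to X$, and let $Z \subseteq X$ be the image of the exceptional locus. Then $\pi_*(a_\ex^2)$ is a cycle $\sum c_iZ_i$, where the $Z_i$ are the two-dimensional components of $Z$. Let $R \subseteq X$ be a general complete intersection surface. Then $\pi^{-1}(R)$ is a smooth surface, and $R$ meets $Z$ transversally in finitely many smooth points of the $Z_i$. The coefficient $c_i$ is the self-intersection of the part of $a_\ex|_{\pi^{-1}(R)}$ lying over any one point of $R \cap Z_i$. Exceptional curves on a surface have a negative definite intersection matrix. Hence, $c_i \le 0$, as required.

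Choose $C_0$ with $C_0\omega^2 \ge \alpha$. Taking $\beta = \alpha$ and $\beta = C_0\omega^2 - \alpha$ gives
\[ 0 \le -\alpha\,a_\ex^2 \le -C_0\,\omega^2a_\ex^2. \]
By the projection formula,
\begin{equation}\label{eq:orthogonal}
\alpha\,ab = \alpha\,a_Xb_X + \alpha\,a_\ex b_\ex \quad\text{and}\quad \|a\|_\omega^2 = \|a_X\|_\omega^2 - \omega^2a_\ex^2.
\end{equation}
The term $\alpha\,a_Xb_X$ is bounded as claimed because $\|\cdot\|_\omega$ is a norm on $N^1(X)$. The term $\alpha\,a_\ex b_\ex$ is bounded by the Cauchy--Schwarz inequality for the semidefinite form $-\alpha\,a_\ex b_\ex$.
\end{proof}

The next lemma writes a class of small Hodge norm as a difference of small pseudoeffective classes. It is an analogue of the fact that passing from a function to its absolute value does not increase the Dirichlet energy.

\begin{lemma}\label{lem:absolute}
There is a constant $C$, depending only on $(X, \omega)$, with the following property. Let $K \in \bN^1(X)$ be nef with $\deg K \le 5$, and set $M \coloneqq \omega + K$. For every $a \in \bN^1(X)$, there is a class $D \in \bN^1(X)$ such that $D + a$ and $D - a$ are pseudoeffective and
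\[ D \cdot M^3 \le C\,\|a\|_M. \]
\end{lemma}
\begin{proof}
In this proof, $C$ denotes constants depending only on $(X, \omega)$. All the numbers $M^k\omega^{4-k}$ lie between $1$ and $C$ by \eqref{eq:degree}. By \eqref{eq:orthogonal} and Corollary~\ref{cor:compare},
\[ \|a_X\|_\omega \le \|a\|_\omega \le C\,\|a\|_M. \]
Hence, there is a number $t$ with $0 \le t \le C\,\|a\|_M$ such that $t\omega \pm a_X$ are nef. The nef classes $t\omega$ and $t\omega + a_X$ have degree at most $2t$, so $\|a_X\|_M \le Ct$ by \eqref{eq:degree} and \eqref{eq:nefnorm}. It follows that $\|a_\ex\|_M \le C\,\|a\|_M$.

Write $a_\ex = F_+ - F_-$ on some model, where $F_+$ and $F_-$ are effective exceptional real divisors without common components. Set $F \coloneqq F_+ + F_-$. Then $F^2 - a_\ex^2 = 4F_+F_-$ is an effective class. For $A, B \in \{\omega, M\}$, Lemma~\ref{lem:mixed} therefore gives
\begin{equation}\label{eq:markov}
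F^2AB \ge a_\ex^2AB \ge -C\,\|a\|_M^2.
\end{equation}

Set $f_k \coloneqq FM^k\omega^{3-k}$, so that $f_0 = 0$. For $k \in \{0, 1, 2\}$, choose $A$ and $B$ with $AB = M^k\omega^{2-k}$. By \eqref{eq:cs}, \eqref{eq:nefnorm} and \eqref{eq:markov},
\[ f_{k+1}^2 = (FMAB)^2 \le |F|_{AB;\omega}^2\,|M|_{AB;\omega}^2 \le C\bigl(f_k^2 + \|a\|_M^2\bigr). \]
Thus, $f_3 \le C\,\|a\|_M$, and $D \coloneqq t\omega + F$ has the required properties.
\end{proof}

\section{Cube Roots of Curve Classes}\label{sec:roots}

Lehmann and Xiao \cite{LX} showed that a curve class that is positive on all nonzero pseudoeffective divisor classes is a positive intersection power of a big divisor class. Its root need not be a nef class on any model \cite{DF2}, so we have to approximate it. This section gives an approximation from above, with a nef error. We use the notation $\langle \zeta^3 \rangle$ of Theorem~\ref{thm:bfj}.

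\begin{lemma}\label{lem:positive}
Let $\zeta$ be a big divisor class on a smooth projective fourfold $Y$.
\begin{enumerate}
\item\label{item:addnef} If $A \in N^1(Y)$ is nef, then $\langle (\zeta + A)^3 \rangle \ge \langle \zeta^3 \rangle$.
\item\label{item:subtract} Let $\pi \colon Y' \to Y$ be a model, and let $G$ be an effective real divisor on $Y'$ such that $\vol(\pi^*\zeta - G) = \vol(\zeta)$. Then $\langle (\pi^*\zeta - G)^3 \rangle = \pi^*\langle \zeta^3 \rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D \in N^1(Y)$ be pseudoeffective. By Theorem~\ref{thm:bfj}, the function
\[ t \mapsto \vol(\zeta + A + tD) - \vol(\zeta + tD) = 4\int_0^1 \langle (\zeta + sA + tD)^3 \rangle \cdot A \, ds \]
is nondecreasing for $t \ge 0$. Its derivative at $t = 0$ is $4\bigl(\langle (\zeta + A)^3 \rangle - \langle \zeta^3 \rangle\bigr) \cdot D$, which proves (\ref{item:addnef}).

For every $b \in N^1(Y')$, we have
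\[ \vol(\pi^*\zeta - G + b) \le \vol(\pi^*\zeta + b) \le \vol(\zeta + \pi_*b). \]
The two outer functions are differentiable at $b = 0$ and have the same value there. Hence, their differentials at $b = 0$ agree, which proves (\ref{item:subtract}).
\end{proof}

\begin{proposition}\label{prop:root}
Let $X$ be a smooth projective fourfold, let $\gamma \in \bN^3(X)$ be nef, and let $\varepsilon > 0$. There is a nef and big class $L \in \bN^1(X)$ such that
\[ L^3 \ge \gamma \quad\text{and}\quad (L^3 - \gamma) \cdot \omega \le \varepsilon. \]
\end{proposition}
\begin{proof}
Let $Y$ be a model on which $\gamma$ is defined. After adding to $\gamma$ the cube of a small ample class on $Y$, we may assume that $\gamma$ is positive on every nonzero pseudoeffective class in $N^1(Y)$. The pseudoeffective classes $\zeta$ with $\gamma \cdot \zeta = 1$ then form a compact set. The volume attains its maximum on this set at a big class $\zeta$, and Theorem~\ref{thm:bfj} shows that $\langle \zeta^3 \rangle$ is a positive multiple of $\gamma$. After rescaling $\zeta$, we have $\langle \zeta^3 \rangle = \gamma$.

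Choose a $\mathbb{Q}$-divisor $\zeta'$ such that $\zeta' - \zeta$ is a small ample class. By Theorem~\ref{thm:multiplier}, there is an ample class $A$ on $Y$ such that, for every sufficiently divisible $m$, we can find a model $\pi \colon Y' \to Y$ and an effective $\mathbb{Q}$-divisor $G$ on $Y'$ for which
\[ L \coloneqq \pi^*(\zeta' + A/m) - G \]
is nef and $\vol(\pi^*\zeta' - G) = \vol(\zeta')$. In particular, $L$ is big. By Lemma~\ref{lem:positive},
\[ L^3 = \langle L^3 \rangle \ge \langle (\pi^*\zeta' - G)^3 \rangle = \pi^*\langle \zeta'^3 \rangle \ge \pi^*\gamma. \]
On the other hand, Theorem~\ref{thm:bfj} and Lemma~\ref{lem:positive}(\ref{item:subtract}) give
\[ L^3 \cdot \omega \le \langle (\zeta' + A/m)^3 \rangle \cdot \omega. \]
The right-hand side tends to $\gamma \cdot \omega$ as $m \to \infty$ and $\zeta' \to \zeta$.
\end{proof}

\section{Global Theory}\label{sec:global}

We now prove the lower bound for the self-intersection of a nef class. Let $X$ be a smooth projective fourfold. For a nef class $\alpha \in N^2(X)$, recall that
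\[ \fm(\alpha) = \inf \left\{ \frac{\alpha\,h^2}{\sqrt{h^4}} \;\middle|\; h \in \bN^1(X) \text{ nef and big} \right\}. \]
As an infimum of nonnegative linear functions, $\fm$ is nonnegative, homogeneous and superadditive on the nef cone.

\subsection{Almost Critical Polarizations}

\begin{proposition}\label{prop:critical}
Let $\alpha \in N^2(X)$ satisfy $\alpha \ge \kappa\omega^2$ for some $\kappa > 0$, and let $\varepsilon > 0$. There are an ample class $H$ on a model of $X$ and a real number $\mu$ such that
\[ \bigl|(\alpha H - \mu H^3) \cdot a\bigr| \le \varepsilon\,\|a\|_H \]
for all $a \in \bN^1(X)$.
\end{proposition}

The proof has five steps and involves three parameters, chosen in this order: a small number $c \in (0, 1]$, a smaller number $w > 0$, and a large integer $j$. We write $C$ for constants depending only on $(X, \omega, \alpha, \kappa)$. Constants that may also depend on $c$, or on $c$ and $w$, are written $C_c$ or $C_{c,w}$. No constant depends on $j$.

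\subsubsection*{Step 1}
We choose a minimizing sequence for a perturbed problem. Set
\[ J \coloneqq \inf \left\{ \alpha\,(h + c\omega)^2 \;\middle|\; h \in \bN^1(X) \text{ nef},\ h^4 = 1 \right\}. \]
Then $0 \le J \le 4\,\alpha\,\omega^2$. For $j \ge 1$, choose a nef class $h_j$ with $h_j^4 = 1$ such that $A_j \coloneqq h_j + c\omega$ satisfies $\alpha A_j^2 \le J + 1/j$. Then $\kappa\,\omega^2A_j^2 \le \alpha A_j^2 \le C$. By Theorem~\ref{thm:index}, we have $\omega A_j^3 \ge 1$ and $(\omega^3A_j)(\omega A_j^3) \le (\omega^2A_j^2)^2$. Hence,
\begin{equation}\label{eq:degh}
\deg h_j \le \deg A_j \le C.
\end{equation}
The curve class $\gamma_j \coloneqq \alpha A_j$ satisfies $\gamma_j \ge \kappa c\,\omega^3$ and $\gamma_j \cdot \omega \le C$.

\subsubsection*{Step 2}
We take an approximate cube root of $\gamma_j$. By Proposition~\ref{prop:root}, there are a nef class $\ell_j$ with $\ell_j^4 = 1$ and a number $\mu_j > 0$ such that
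\begin{equation}\label{eq:remainder}
r_j \coloneqq \mu_j\ell_j^3 - \gamma_j \ge 0 \quad\text{and}\quad r_j \cdot \omega \le 1/j.
\end{equation}
By Theorem~\ref{thm:index}, we have $\ell_j^3\omega \ge 1$ and $\deg \ell_j \ge 1$. Intersecting $r_j$ with $\omega$ gives $\mu_j \le C$, and intersecting it with $\ell_j$ gives $\kappa c \deg \ell_j \le \gamma_j \cdot \ell_j \le \mu_j$. Thus,
\begin{equation}\label{eq:degl}
\kappa c \le \mu_j \le C \quad\text{and}\quad \deg \ell_j \le C_c.
\end{equation}
By \eqref{eq:degree}, both $r_j \cdot h_j$ and $r_j \cdot \ell_j$ tend to $0$ as $j \to \infty$.

\subsubsection*{Step 3}
We show that $\ell_j$ is close to $h_j$. For $t \in [0, 1]$, set
\[ h_j(t) \coloneqq \frac{h_j + t\ell_j}{\bigl((h_j + t\ell_j)^4\bigr)^{1/4}} \quad\text{and}\quad F_j(t) \coloneqq \alpha\,\bigl(h_j(t) + c\omega\bigr)^2. \]
Then $F_j(t) \ge J \ge F_j(0) - 1/j$. The denominator of $h_j(t)$ is at least $1$, and all intersection numbers involved are bounded by $C_c$. Hence, $|F_j''| \le C_c$ on $[0, 1]$, so $F_j'(0) \ge -1/(jt) - C_ct$ for all $t \in (0, 1]$. It follows that $\liminf_j F_j'(0) \ge 0$. By Step 2,
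\[ F_j'(0) = 2\,\gamma_j \cdot \bigl(\ell_j - (h_j^3\ell_j)\,h_j\bigr) = 2\mu_j\bigl(1 - (h_j^3\ell_j)(h_j\ell_j^3)\bigr) + o(1). \]
By Theorem~\ref{thm:index}, each number $h_j^i\ell_j^{4-i}$ is at least $1$, and $h_j^2\ell_j^2 \le (h_j^3\ell_j)^2$. Since $\mu_j \ge \kappa c$, we conclude that $h_j^i\ell_j^{4-i} \to 1$ for every $i$. Expanding the definition of the Hodge norm now gives
\[ \delta_j \coloneqq \|\ell_j - h_j\|_{\ell_j + h_j} \to 0. \]
Since $\ell_j^3 - h_j^3 = (\ell_j - h_j)(\ell_j^2 + \ell_jh_j + h_j^2)$, Lemma~\ref{lem:mixed} yields
\begin{equation}\label{eq:cubes}
\bigl|(\ell_j^3 - h_j^3) \cdot a\bigr| \le 75\,\delta_j\,\|a\|_{\ell_j + h_j}
\end{equation}
for all $a \in \bN^1(X)$.

\subsubsection*{Step 4}
We find a Hodge norm in which the remainder $r_j$ is small. Applying Proposition~\ref{prop:root} to $\omega^3 + jr_j$, we obtain a nef class $K_j$ with
\[ K_j^3 \ge \omega^3 + jr_j \quad\text{and}\quad K_j^3\,\omega \le 3. \]
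By the first inequality and Theorem~\ref{thm:index},
\[ \deg K_j \le K_j^4 \le (K_j^3\,\omega)^{4/3} \le 5. \]
Given $a \in \bN^1(X)$, let $D$ be the class provided by Lemma~\ref{lem:absolute} for $K = K_j$. Since $r_j$ is nef and $D \pm a$ are pseudoeffective,
\begin{equation}\label{eq:rsmall}
|r_j \cdot a| \le r_j \cdot D \le \frac{1}{j}\,K_j^3 \cdot D \le \frac{1}{j}\,(\omega + K_j)^3 \cdot D \le \frac{C}{j}\,\|a\|_{\omega + K_j}.
\end{equation}

\subsubsection*{Step 5}
We define $H$. Choose a model on which $h_j$, $\ell_j$ and $K_j$ are defined, and an ample class $\Theta_j$ of degree $1$ on it. Set
\[ G_j \coloneqq \ell_j + K_j + \Theta_j, \qquad u \coloneqq c\omega + wG_j, \qquad H \coloneqq h_j + u. \]
Then $H$ is ample on this model, and $\deg G_j \le C_c$. We take $w \le c$ so small that $\deg u \le 2c$ for all $j$. By \eqref{eq:degh}, we then have $\deg H \le C$ and $1 \le H^4 \le C$. Moreover,
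\[ H \ge c\,\omega, \qquad H \ge w(\ell_j + h_j), \qquad H \ge w(\omega + K_j). \]
Hence, Corollary~\ref{cor:compare} gives
\begin{equation}\label{eq:three_norms}
\|a\|_\omega \le C_c\,\|a\|_H \quad\text{and}\quad \|a\|_{\ell_j + h_j} + \|a\|_{\omega + K_j} \le C_{c,w}\,\|a\|_H.
\end{equation}

By \eqref{eq:remainder}, the error decomposes as
\[ \alpha H - \mu_jH^3 = \bigl(\mu_j(\ell_j^3 - h_j^3) - r_j\bigr) + w\,\alpha G_j - \mu_j\,u\,(H^2 + Hh_j + h_j^2). \]
We intersect each of the three terms with $a$. The first contributes at most $C_{c,w}(\delta_j + 1/j)\|a\|_H$ in absolute value, by \eqref{eq:degl}--\eqref{eq:three_norms}. For the second, Lemma~\ref{lem:alpha}, \eqref{eq:nefnorm} and \eqref{eq:three_norms} give
\[ |w\,\alpha\,G_ja| \le Cw\,\|G_j\|_\omega\,\|a\|_\omega \le C_c\,w\,\|a\|_H. \]
For the third, we have $\|u\|_H \le Cc$ by \eqref{eq:degree} and \eqref{eq:nefnorm}. Since $H \ge h_j$, Lemma~\ref{lem:mixed} gives
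\[ \bigl|\mu_j\,u\,a\,(H^2 + Hh_j + h_j^2)\bigr| \le 75\,\mu_j\,\|u\|_H\,\|a\|_H \le Cc\,\|a\|_H. \]
Altogether,
\[ \bigl|(\alpha H - \mu_jH^3) \cdot a\bigr| \le \bigl(Cc + C_c\,w + C_{c,w}(\delta_j + 1/j)\bigr)\,\|a\|_H. \]
We choose $c$, then $w$, and then $j$, so that each of the three summands is at most $\varepsilon/3$. This proves Proposition~\ref{prop:critical}. \qed

\subsection{Positivity of Squares}

\begin{theorem}[Lower Bound]\label{thm:lower}
Let $X$ be a smooth projective fourfold, and let $\alpha \in N^2(X)$ be nef. Then $\alpha^2 \ge \fm(\alpha)^2$.
\end{theorem}
\begin{proof}
For $\kappa > 0$, we have $\fm(\alpha + \kappa\omega^2) \ge \fm(\alpha)$. Letting $\kappa \to 0$, we see that it suffices to treat classes $\alpha$ as in Proposition~\ref{prop:critical}. Fix $\varepsilon > 0$, and let $H$ and $\mu$ be given by that proposition, with $H$ ample on a model $Y$.

By Theorem~\ref{thm:hr}, there is a class $b \in N^1(Y)$ such that $\alpha H = bH^2$ and $\alpha^2 \ge b^2H^2$. Write $b = \lambda H + b_0$ with $b_0H^3 = 0$, so that $\lambda = \alpha H^2/H^4$. Then
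\[ \|b_0\|_H^2 = -b_0^2H^2 = -(\alpha H - \mu H^3) \cdot b_0 \le \varepsilon\,\|b_0\|_H. \]
Hence, $\|b_0\|_H \le \varepsilon$, and
\[ \alpha^2 \ge b^2H^2 = \frac{(\alpha H^2)^2}{H^4} - \|b_0\|_H^2 \ge \fm(\alpha)^2 - \varepsilon^2. \]
Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{theorem}\label{thm:square}
Let $k \ge 1$ be an integer. The following are equivalent.
\begin{enumerate}
\item On every smooth projective variety, the square of every nef class of codimension $k$ is nef.
\item $k \le 2$.
\end{enumerate}
\end{theorem}
\begin{proof}
The case $k = 1$ is due to Kleiman \cite{Kleiman}. Let $\alpha \in N^2(V)$ be nef, and let $Z \subseteq V$ be a subvariety of dimension four. Let $f \colon X \to V$ be the composite of a projective resolution of $Z$ with the inclusion. Then $f^*\alpha$ is nef, so $\alpha^2 \cdot Z = (f^*\alpha)^2 \ge 0$ by Theorem~\ref{thm:lower}.

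Now let $k \ge 3$. By \cite{DELV}, some abelian fourfold $B$ carries a nef class $\alpha_1 \in N^2(B)$ that is not pseudoeffective. The nef and pseudoeffective cones in $N^2(B)$ are dual, so there is a nef class $\alpha_2 \in N^2(B)$ with $\alpha_1\alpha_2 < 0$. On $B \times \PP^{k-2} \times \PP^{k-2}$, with hyperplane classes $x$ and $y$, the class
\[ \alpha_1x^{k-2} + \alpha_2y^{k-2} \]
is nef of codimension $k$. Its square has degree $2\,\alpha_1\alpha_2 < 0$.
\end{proof}

\begin{corollary}\label{cor:psef}
Let $X$ be a smooth projective fourfold, and let $\alpha, \beta \in N^2(X)$ be nef. Then
\[ \alpha \cdot \beta \ge -\sqrt{(\alpha^2)(\beta^2)}. \]
If $\alpha^2 = 0$, then $\alpha$ is pseudoeffective.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:lower}, we have $(\alpha + t\beta)^2 \ge 0$ for all $t > 0$. Thus, $-2\,\alpha\beta \le \alpha^2/t + t\beta^2$, and taking the infimum over $t$ gives the inequality. If $\alpha^2 = 0$, then $\alpha$ is nonnegative on the whole nef cone, and hence is pseudoeffective.
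\end{proof}

\section{Local Theory}\label{sec:local}

In this section, $S$ is a smooth connected surface in a smooth projective fourfold $X$, and its normal bundle $N$ is nef. We set $e \coloneqq S^2 = c_2(N)$. We first bound $e$ from above when $X$ is the projective completion of $N$, and then reduce the general case to this one.

Let $P \to S$ be the bundle of lines in $N$, with tautological subbundle $\cO(-1)$. The class
\[ \xi \coloneqq c_1\bigl(N_P/\cO(-1)\bigr) \in N^1(P) \]
is nef, since it comes from a quotient of a nef bundle. The exceptional divisor $E$ of $\Bl_SX$ is isomorphic to $P$. By the key formula \cite[Proposition~6.7(a)]{Fulton}, the pullback of the class $S$ to $\Bl_SX$ is the pushforward of $\xi$ from $E$.

We recall that the class $S \in N^2(X)$ is nef; compare \cite{FL1}. Indeed, $e \ge 0$ by \cite[Theorem~8.2.1]{Laz}. If $Z \neq S$ is an irreducible surface, then its strict transform cuts out an effective $1$-cycle on $E$, and $S \cdot Z$ is the degree of $\xi$ on this cycle.

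\subsection{The Normal Cone}

Let $X_0$ be the bundle of lines in $N \oplus \cO_S$. It contains $S$ as the zero section, with normal bundle $N$. The blowup $\Bl_SX_0$ is a $\PP^1$-bundle over $P$, and its exceptional divisor $E$ is a section. Thus, $\xi$ extends to a nonzero nef class in $\bN^1(X_0)$, and
\begin{equation}\label{eq:key}
S = E\,\xi \quad\text{in } \bN^2(X_0).
\end{equation}
In particular, $E^2\xi^2 = e$. For nef $h \in \bN^1(X_0)$, consider the nonnegative numbers
\[ Q(h) \coloneqq S\,h^2 \quad\text{and}\quad W(h) \coloneqq S\,h\,\xi. \]

\begin{lemma}\label{lem:cubic}
Suppose that $e > 0$. Every nef class $h \in \bN^1(X_0)$ satisfies
\[ e \cdot h^3\xi \le 2\,Q(h)\,W(h). \]
\end{lemma}
\begin{proof}
By continuity, we may assume that $h$ is ample on a model dominating $\Bl_SX_0$. The class $\xi^2$ is pseudoeffective, and it is nonzero because $E^2\xi^2 = e$. Hence, $p \coloneqq h^2\xi^2 > 0$. By \eqref{eq:key}, we have $Q \coloneqq Q(h) = h^2\xi E$ and $W \coloneqq W(h) = h\,\xi^2E$. Theorem~\ref{thm:index} for the pair $(\xi, \xi)$ gives
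\[ W^2 \ge p\,e > 0. \]
For $\lambda > 0$, the same theorem for the pair $(h, \xi)$ and the class $E + \lambda\xi$ gives
\[ (Q + \lambda p)^2 \ge (h^3\xi)\bigl(h\,\xi E^2 + 2\lambda W + \lambda^2h\,\xi^3\bigr). \]
Here, $h\,\xi^3 \ge 0$, and $h\,\xi E^2 = S\,h\,E \ge 0$ because $S$ is nef and $E$ is effective. Therefore,
\[ 2\,W \cdot h^3\xi \le \inf_{\lambda > 0} \frac{(Q + \lambda p)^2}{\lambda} = 4\,Q\,p \le \frac{4\,Q\,W^2}{e}. \qedhere \]
\end{proof}

Lemma~\ref{lem:cubic} compares the derivatives of $e \cdot h^4$ and $2\,Q(h)^2$ in the direction $\xi$. We integrate it by subtracting small multiples of $\xi$ from $h$.

\begin{proposition}\label{prop:cone}
Every nef class $h \in \bN^1(X_0)$ satisfies $e \cdot h^4 \le 2\,Q(h)^2$.
\end{proposition}
\begin{proof}
We may assume that $e > 0$. Fix $\delta > 0$, and define nef classes $h_0 \coloneqq h, h_1, \ldots$ as follows. If $h_k^4 \le 4\delta\,h_k^3\xi + \delta^2$, we stop. Otherwise, Theorem~\ref{thm:volume} shows that $h_k - \delta\xi$ is big and provides a nef class $h_{k+1}$ such that $h_k - \delta\xi - h_{k+1}$ is pseudoeffective and
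\[ h_{k+1}^4 \ge h_k^4 - 4\delta\,h_k^3\xi - \delta^2. \]
Take degrees with respect to an ample class on $X_0$. Since $\xi$ is nef and nonzero, $\deg \xi > 0$ by \eqref{eq:degree}. Each step lowers the degree by at least $\delta\deg\xi$. Hence, the process stops at an index $n \le \deg h/(\delta\deg\xi)$, and
\begin{equation}\label{eq:telescope}
h^4 \le 4\delta\sum_{k=0}^n h_k^3\xi + (n + 1)\,\delta^2.
\end{equation}

If $A$ and $B$ are nef and $A - B$ is pseudoeffective, then $Q(A) - Q(B) = S(A + B)(A - B) \ge 0$. Thus, for $1 \le k \le n$,
\[ Q(h_{k-1}) \ge Q(h_k + \delta\xi) \ge Q(h_k) + 2\delta\,W(h_k). \]
Squaring and applying Lemma~\ref{lem:cubic}, we obtain
\[ Q(h_{k-1})^2 - Q(h_k)^2 \ge 4\delta\,Q(h_k)\,W(h_k) \ge 2\delta e \cdot h_k^3\xi. \]
We sum over $k$ and substitute in \eqref{eq:telescope}. This gives
\[ e \cdot h^4 \le 2\,Q(h)^2 + 4\delta e \cdot h^3\xi + e\,(n + 1)\,\delta^2. \]
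The last two terms tend to $0$ with $\delta$.
\end{proof}

\subsection{Comparison with the Normal Cone}

We move a polarization from $X$ to $X_0$ by replacing its sections with their initial forms along $S$.

\begin{proposition}\label{prop:degenerate}
Let $h$ be an ample divisor on a model $Y$ of $X$ dominating $\Bl_SX$, and let $0 < \varepsilon < h^4$. There is a nef class $h' \in \bN^1(X_0)$ such that
\[ h'^4 \ge h^4 - \varepsilon \quad\text{and}\quad S\,h'^2 \le S\,h^2. \]
\end{proposition}
\begin{proof}
Let $\mathcal{X}$ be the blowup of $X \times \PP^1$ along $S \times \{0\}$, and let $\tau$ be the coordinate on $\PP^1$. The fiber of $\mathcal{X}$ over $0$ is the union of $\Bl_SX$ and the exceptional divisor $X_0$. For $f \in \CC(X)^\times$, we have $\ord_{X_0}f = \ord_Ef$, while $\ord_{X_0}\tau = 1$. We define the initial form of $f$ by
\[ \init(f) \coloneqq \bigl(\tau^{-\ord_Ef}f\bigr)\big|_{X_0} \in \CC(X_0)^\times. \]
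It is multiplicative in $f$.

Choose an admissible flag on $Y$ whose divisorial member is the strict transform of $E$ and whose point lies outside the support of $h$; we may first replace $h$ by a linearly equivalent divisor. Let $g$ be a local equation of the strict transform at that point. The flag defines the valuation
\[ \nu(f) = \bigl(k,\ \nu'\bigl((f/g^k)|_E\bigr)\bigr) \in \mathbb{Z}^4, \qquad k = \ord_Ef, \]
where $\nu'$ is the valuation of $\CC(E) = \CC(P)$ defined by the rest of the flag. The function $z \coloneqq \init(g)$ is homogeneous of degree one on the fibers of $N$, so it is transcendental over $\CC(P)$. Moreover, $\init(f) = z^k\,(f/g^k)|_E$. Hence, functions with distinct values of $\nu$ have linearly independent initial forms.

We regard $H^0(Y, mh)$ as a subspace of $\CC(X)$, and we let $\Gamma_m$ be the set of values of $\nu$ on its nonzero elements. Choose $m$ so large that $mh$ is very ample and Theorem~\ref{thm:okounkov} applies. Choose a basis $f_0, \ldots, f_n$ of $H^0(Y, mh)$ whose values are the elements of $\Gamma_m$, and consider the rational map
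\[ \Phi \coloneqq \bigl[\tau^{-\ord_Ef_0}f_0 : \cdots : \tau^{-\ord_Ef_n}f_n\bigr] \colon \mathcal{X} \dashrightarrow \PP^n. \]
Its restriction to $X_0$ is $[\init(f_0) : \cdots : \init(f_n)]$. The monomials of degree $k$ in the $\init(f_i)$ span a space of dimension at least $\#(k \star \Gamma_m)$. By Theorem~\ref{thm:okounkov}, the closure of the image of $X_0$ is therefore a fourfold of degree at least $m^4(h^4 - \varepsilon)$.

Choose a birational morphism $\mathcal{Y} \to \mathcal{X}$ from a smooth projective variety such that $\Phi$ becomes a morphism and the strict transform $Y_0$ of $X_0$ is smooth. Set
\[ \mathcal{H} \coloneqq \frac{1}{m}\,\Phi^*\cO(1) \quad\text{and}\quad h' \coloneqq \mathcal{H}|_{Y_0}. \]
Then $h'$ is nef and $h'^4 \ge h^4 - \varepsilon$. A general fiber of $\mathcal{Y} \to \PP^1$ is a model of $X$. On it, $\Phi$ is the map defined by $|mh|$ up to a change of coordinates, so $\mathcal{H}$ restricts to the class $h \in \bN^1(X)$.

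Let $\mathcal{S} \subseteq \mathcal{X}$ be the strict transform of $S \times \PP^1$. It meets both $X_0$ and the general fiber transversally in $S$, and it is disjoint from $\Bl_SX$. Hence, its class is nef on each component of the fiber of $\mathcal{X}$ over $0$. Let $\sigma$ be the pullback of this class to $\mathcal{Y}$, and write the fiber of $\mathcal{Y}$ over $0$ as $Y_0 + \sum m_iT_i$ with $m_i > 0$. Each $T_i$ maps into $X_0$ or into $\Bl_SX$, so $\sigma\,\mathcal{H}^2\,T_i \ge 0$. Since all fibers are numerically equivalent,
\[ S\,h^2 = \sigma\,\mathcal{H}^2\Bigl(Y_0 + \sum m_iT_i\Bigr) \ge \sigma\,\mathcal{H}^2\,Y_0 = S\,h'^2. \qedhere \]
\end{proof}

\begin{theorem}[Upper Bound]\label{thm:upper}
Let $S$ be a smooth connected surface with nef normal bundle in a smooth projective fourfold $X$. Every nef class $h \in \bN^1(X)$ satisfies
\[ (S^2)(h^4) \le 2\,(S\,h^2)^2. \]
Consequently, $\fm(S)^2 \le S^2 \le 2\,\fm(S)^2$.
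\end{theorem}
\begin{proof}
By continuity and homogeneity, we may assume that $h$ is an ample divisor on a model dominating $\Bl_SX$. Propositions~\ref{prop:cone} and~\ref{prop:degenerate} give
\[ e\,(h^4 - \varepsilon) \le e \cdot h'^4 \le 2\,(S\,h'^2)^2 \le 2\,(S\,h^2)^2 \]
for all small $\varepsilon > 0$. This proves the first assertion, and the second follows from it and Theorem~\ref{thm:lower}.
\end{proof}

\subsection{Disjoint Surfaces}

\begin{theorem}\label{thm:three}
Let $S_1, \ldots, S_r$ be smooth connected surfaces with nef normal bundles in a smooth projective fourfold. For all real numbers $x_1, \ldots, x_r \ge 0$,
\[ \Bigl(\sum_{i=1}^r x_iS_i\Bigr)^2 \ge \frac{1}{2}\Bigl(\sum_{i=1}^r x_i\sqrt{S_i^2}\Bigr)^2. \]
In particular, if the $S_i$ are pairwise disjoint and $S_i^2 > 0$ for all $i$, then $r \le 2$.
\end{theorem}
\begin{proof}
The class $\alpha \coloneqq \sum x_iS_i$ is nef. By Theorem~\ref{thm:lower}, the superadditivity of $\fm$, and Theorem~\ref{thm:upper},
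\[ \sqrt{\alpha^2} \ge \fm(\alpha) \ge \sum_{i=1}^r x_i\,\fm(S_i) \ge \frac{1}{\sqrt{2}}\sum_{i=1}^r x_i\sqrt{S_i^2}. \]
For the last assertion, take $x_i = 1/\sqrt{S_i^2}$. The inequality then reads $r \ge r^2/2$.
\end{proof}

\begin{example}
Let $X \subseteq \PP^5$ be the quadric $x_0y_0 + x_1y_1 + x_2y_2 = 0$, with hyperplane class $h$. The planes $S_1 = \{x = 0\}$ and $S_2 = \{y = 0\}$ are disjoint. Their normal bundles are globally generated because $X$ is homogeneous. Moreover,
\[ S_i^2 = 1, \qquad S_i\,h^2 = 1, \qquad h^4 = 2. \]
Thus, the constant $2$ in Theorem~\ref{thm:upper} and both assertions of Theorem~\ref{thm:three} are sharp.
\end{example}

\begin{remark}
The connectedness of $S$ is needed in Theorem~\ref{thm:upper}. In the example above, a third plane disjoint from the first two does not exist, but disconnected surfaces can be found on a blowup. Let $X$ be the blowup of $\PP^2 \times \PP^2$ at a point, or simply $\PP^2 \times \PP^2$ itself if one allows reducible cycles. On $\PP^2 \times \PP^2$, with hyperplane classes $x$ and $y$, the nef class $\alpha = x^2 + y^2$ and the ample class $h = x + y$ satisfy $(\alpha^2)(h^4) = 3\,(\alpha h^2)^2$. We use only this last computation: it shows that the constant $2$ does not extend to arbitrary nef classes, and we make no claim about disconnected smooth surfaces.
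\end{remark}

\section{Further Questions}\label{sec:questions}

\subsection*{An Upper Bound for All Nef Classes}

Is there an absolute constant $C$ such that $\alpha^2 \le C\,\fm(\alpha)^2$ for every nef class of codimension two on every smooth projective fourfold? The class $x^2 + y^2$ on $\PP^2 \times \PP^2$ shows that $C$ would be at least $3$. Our proof of Theorem~\ref{thm:upper} uses the surface itself, and not only its class.

\subsection*{Higher Powers}

Theorem~\ref{thm:square} says nothing about $\alpha^3$ for a nef class $\alpha$ of codimension two. The Hodge--Riemann relations are quadratic, so a critical polarization does not visibly control the sign of this class.

\subsection*{Positive Characteristic}

The statement of Theorem~\ref{thm:square} makes sense over any field. Our proof uses characteristic zero through the Hodge--Riemann relations, resolution of singularities and multiplier ideals. We do not know whether the theorem holds in characteristic $p$.

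\appendix

\section{Positivity of Divisors}\label{sec:appendix}

We state here, in dimension four, the known results used in the paper. Let $Y$ be a smooth complex projective fourfold.

\subsection{Hodge Theory}

\begin{theorem}[Hodge index and Khovanskii--Teissier, {\cite[\S1.6]{Laz}}]\label{thm:index}
Let $A, B, h \in N^1(Y)$ be nef. The form $(a, b) \mapsto abAB$ on $N^1(Y)$ has at most one positive eigenvalue. In particular,
\[ (ahAB)^2 \ge (a^2AB)(h^2AB) \]
for all $a \in N^1(Y)$. The sequence $A^iB^{4-i}$ is log-concave, and $A^iB^{4-i} \ge (A^4)^{i/4}(B^4)^{1-i/4}$.
\end{theorem}

\begin{theorem}[Hodge--Riemann]\label{thm:hr}
Let $H \in N^1(Y)$ be ample, and let $\alpha \in N^2(Y)$. There is a unique $b \in N^1(Y)$ with $\alpha H = bH^2$, and it satisfies $\alpha^2 \ge b^2H^2$.
\end{theorem}
\begin{proof}
The form $abH^2$ is nondegenerate on $N^1(Y)$, which gives $b$. By the hard Lefschetz theorem and the Lefschetz theorem on $(1,1)$-classes, numerical and homological equivalence agree for curves. Hence, any cycle representing $\alpha - bH$ has a primitive real cohomology class of type $(2,2)$. The Hodge--Riemann relations \cite[Theorem~6.32]{Voisin} give $0 \le (\alpha - bH)^2 = \alpha^2 - b^2H^2$.
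\end{proof}

\subsection{Volumes}

The volume is a continuous function on $N^1(Y)$, homogeneous of degree four and positive exactly on the big cone \cite[\S2.2]{Laz}. It is invariant under pullback to a model. It does not decrease under birational pushforward or under adding a pseudoeffective class.

\begin{theorem}[Siu and Fujita, {\cite[\S2.2 and Theorem~11.4.4]{Laz}}]\label{thm:volume}
The following hold.
\begin{enumerate}
\item\label{item:siu} If $A, B \in N^1(Y)$ are nef, then $\vol(A - B) \ge A^4 - 4A^3B$.
\item If $\zeta \in N^1(Y)$ is big and $\varepsilon > 0$, then there is a nef class $h$ on a model of $Y$ such that $\zeta - h$ is pseudoeffective and $h^4 \ge \vol(\zeta) - \varepsilon$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Boucksom--Favre--Jonsson, {\cite[Theorem~A and \S2]{BFJ}}]\label{thm:bfj}
The volume is continuously differentiable on the big cone. Write its differential at $\zeta$ as $4\langle \zeta^3 \rangle$, with $\langle \zeta^3 \rangle \in N^3(Y)$. If $\zeta$ is nef and big, then $\langle \zeta^3 \rangle = \zeta^3$. If $\zeta$ is big, $D$ is pseudoeffective and $A$ is nef, then
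\[ \langle \zeta^3 \rangle \cdot A \le \langle (\zeta + D)^3 \rangle \cdot A. \]
\end{theorem}

The next statement is the main step in the proof of Fujita's theorem by Demailly, Ein and Lazarsfeld.

\begin{theorem}[{\cite[\S11.4]{Laz}}]\label{thm:multiplier}
There is an ample divisor $A$ on $Y$ with the following property. For every big $\mathbb{Q}$-divisor $\zeta$ and every sufficiently divisible $m > 0$, there are a model $\pi \colon Y' \to Y$ and an effective $\mathbb{Q}$-divisor $G$ on $Y'$ such that $\pi^*(\zeta + A/m) - G$ is nef and $\vol(\pi^*\zeta - G) = \vol(\zeta)$.
\end{theorem}
\begin{proof}
Choose a very ample divisor $B$ such that $A \coloneqq K_Y + 5B$ is ample. Let $\mathcal{J}$ be the asymptotic multiplier ideal of $m\zeta$, and let $\pi$ be a log resolution with $\mathcal{J}\cO_{Y'} = \cO_{Y'}(-mG)$. The sheaf $\cO_Y(m\zeta + A) \otimes \mathcal{J}$ is globally generated \cite[Corollary~11.2.13]{Laz}, which gives nefness. By subadditivity, the base ideal of $|km\zeta|$ is contained in $\mathcal{J}^k$ for all $k \ge 1$ \cite[Theorem~11.1.8 and Corollary~11.2.4]{Laz}, which gives the equality of volumes.
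\end{proof}

\subsection{Flag Valuations}

An \emph{admissible flag} on $Y$ is a chain of subvarieties $Y \supset Y_1 \supset \cdots \supset Y_4$, where $Y_i$ has codimension $i$ and is smooth at the point $Y_4$. Successive orders of vanishing along the flag define a valuation $\nu$ with values in $\mathbb{Z}^4$. For $\Gamma \subseteq \mathbb{Z}^4$, we write $k \star \Gamma$ for the set of sums of $k$ elements of $\Gamma$.

\begin{theorem}[Lazarsfeld--Musta\c{t}\u{a}, {\cite[\S1, Theorem~2.3 and Proposition~3.1]{LM}}]\label{thm:okounkov}
Let $h$ be an ample divisor on $Y$, and let $\Gamma_m$ be the set of values of $\nu$ on the nonzero sections of $mh$. Then $\#\Gamma_m = h^0(Y, mh)$. For every $\varepsilon > 0$ and all sufficiently large $m$,
\[ \liminf_{k \to \infty} \frac{\#(k \star \Gamma_m)}{(km)^4/4!} \ge h^4 - \varepsilon. \]
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BP}
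Z. B\l ocki and S. Pli\'s, \emph{Squares of positive $(p,p)$-forms}, C. R. Math. Acad. Sci. Paris \textbf{351} (2013), 27--32.

\bibitem{BFJ}
S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem{DF1}
N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. (2) \textbf{194} (2021), 299--359.

\bibitem{DF2}
N.-B. Dang and C. Favre, \emph{Intersection theory of nef $b$-divisor classes}, Compos. Math. \textbf{158} (2022), 1563--1594.

\bibitem{DELV}
O. Debarre, L. Ein, R. Lazarsfeld and C. Voisin, \emph{Pseudoeffective and nef classes on abelian varieties}, Compos. Math. \textbf{147} (2011), 1793--1818.

\bibitem{Fulton}
W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{FL1}
W. Fulton and R. Lazarsfeld, \emph{Positivity and excess intersection}, in: Enumerative Geometry and Classical Algebraic Geometry, Progr. Math. \textbf{24}, Birkh\"auser, 1982, 97--105.

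\bibitem{Hartshorne}
R. Hartshorne, \emph{Ample Subvarieties of Algebraic Varieties}, Lecture Notes in Math. \textbf{156}, Springer, 1970.

\bibitem{Kleiman}
S. L. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. (2) \textbf{84} (1966), 293--344.

\bibitem{Laz}
R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{LM}
R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 783--835.

\bibitem{LX}
B. Lehmann and J. Xiao, \emph{Positivity functions for curves on algebraic varieties}, Algebra Number Theory \textbf{13} (2019), 1243--1279.

\bibitem{Ottem}
J. C. Ottem, \emph{Nef cycles on some hyperk\"ahler fourfolds}, arXiv:1505.01477.

\bibitem{Peternell}
T. Peternell, \emph{Submanifolds with ample normal bundles and a conjecture of Hartshorne}, arXiv:0804.1023.

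\bibitem{Voisin}
C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry I}, Cambridge University Press, 2002.

\end{thebibliography}

\end{document}
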